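\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}

\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{lem}[thrm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thrm]{Remark}

\newcommand\Z{\mathbb{Z}}
\newcommand\C{\mathbb{C}}
\newcommand\Q{\mathbb{Q}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\SL}{SL}

\title{Not all links are concordant to homology boundary links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every odd dimension we construct sublinks of homology boundary links that are not topologically concordant to any homology boundary link. The examples in $S^3$ have vanishing Milnor invariants. We use signatures twisted by representations of a pro-$p$ completion to show that no link concordant to one of our examples has a group that maps onto a nonabelian free group.
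\end{abstract}

\maketitle

\section{Introduction}

Let $L$ be a link of $m$ spheres of odd dimension $n$ in $S^{n+2}$, and let $\pi_L$ be the fundamental group of its exterior. The {\em corank} of a group is the largest rank of a free quotient, and $L$ is a {\em homology boundary link} if $\pi_L$ has corank $m$ \cite{smythe}. Boundary links are the basic examples. T. Cochran and K. Orr \cite{co93} proved that there are links, with vanishing Milnor invariants when $n=1$, that are not concordant to boundary links; see also \cite{livingston, gl, levine94}. Their examples are homology boundary links, which left the following question: {\em is every link, with vanishing Milnor invariants when $n=1$, concordant to a homology boundary link?} The purpose of this paper is to show that the answer is no, for all odd $n$ and all $m \geq 2$.

Homology boundary links are sorted by their {\em pattern}, the image of the meridians in the free group \cite{cl}, and a concordance theory for each fixed pattern was developed in \cite{co94}. J. C. Cha and K. H. Ko \cite{chako} state the question above and give a partial answer: for any finite set of patterns there are links that are not concordant to a homology boundary link with one of those patterns. More recently C. Davis, S. Harvey, and J. Park \cite{dhp} recorded the case $n=1$ as open and proposed an obstruction. The difficulty is that all patterns have to be excluded at once. Nilpotent quotients cannot do this, since those of $\pi_L$ agree with those of a free group.

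Our method comes from P. Heck's work on knots in aspherical 3-manifolds \cite{heck}, which builds on that of J. Levine \cite{levine89}, of Cochran, Orr, and P. Teichner \cite{cot}, and of Harvey \cite{harvey08}. Heck carries coefficient systems across a concordance by means of a localization of groups. She then ties knots along curves $\eta$ in the exterior, an operation that the localization does not notice, and finds that a signature invariant records how deep $\eta$ lies in the localized group. We follow the same plan with the pro-$p$ completion as the localization, and with the signatures twisted by representations of finite $p$-groups that were studied in \cite{levine94, friedl, cha}. The new point is that these signatures record much more than depth. They can tell whether an element of a free pro-$p$ group is conjugate to an honest word in the generators.

Fix an odd prime $p$. Let $F$ be a finitely generated free group and let $\Phi \supset F$ be its pro-$p$ completion. For a function $f$ on the unit circle and a unitary matrix $U$, we write $\tr f(U)$ for the sum of the values of $f$ on the eigenvalues of $U$. Step functions on the circle are called {\em independent} if their jumps are in general position, in the sense of Definition \ref{independent}.

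\begin{thrm}
\label{intro conj}
Let $f_1, \ldots, f_r$ be independent step functions and let $\eta_1, \ldots, \eta_r \in \Phi$. Suppose there is a Hermitian matrix $A$ over $\C[F]$ such that
$$\sum_{i=1}^r \tr f_i(\theta(\eta_i)) = \sign \theta(A)$$
for every continuous finite-dimensional unitary representation $\theta$ of $\Phi$. Then each $\eta_i$ is conjugate in $\Phi$ to an element of $F$.
\end{thrm}

In our application the left side is the signature invariant of a link that we construct, and the right side is that of a hypothetical concordant link whose group maps onto $F$. The theorem gives a different conjugating element for each $\eta_i$. Traces in $\SL_2$ do not see this ambiguity, and an action on a tree in the style of M. Culler and P. Shalen \cite{cs} then produces a free quotient.

\begin{lem}
\label{intro corank}
Let $\Gamma$ be a group generated by $g_1, \ldots, g_s$ and let $\varphi: \Gamma \to \Phi$ be a homomorphism. Suppose that $\varphi(g_{i_1} \cdots g_{i_l})$ is conjugate to an element of $F$ whenever $i_1 < \cdots < i_l$. Then $\corank \Gamma$ is at least the minimal number of topological generators of the closure of $\varphi(\Gamma)$.
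\end{lem}

Consequently, finitely many infections (satellite operations along curves in the exterior) suffice to keep the corank of a slice link from increasing under concordance.

\begin{thrm}
\label{slice thm}
Let $R$ be a smoothly slice link in $S^{n+2}$, with $n$ odd. There is a link $L$, obtained from $R$ by infection, such that
$$\corank \pi_{L'} \leq \corank \pi_L = \corank \pi_R$$
for every link $L'$ that is topologically concordant to $L$.
\end{thrm}

Our main result applies the same argument to explicit ribbon links. The examples are as far from homology boundary links as the corank allows, and in $S^3$ they lie arbitrarily deep in the solvable filtration of \cite{cot}.

\begin{thrm}
\label{main}
Let $n \geq 1$ be odd, $m \geq 2$, and $h \geq 0$. There are infinitely many smooth $m$-component links $L$ in $S^{n+2}$, no two of them topologically concordant, such that
\begin{enumerate}
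\item[(i)] $L$ is a sublink of a homology boundary link,
\item[(ii)] if $n=1$ then all Milnor invariants of $L$ vanish and $L$ is $(h)$-solvable, and
\item[(iii)] $\corank \pi_{L'} = 1$ for every link $L'$ that is topologically concordant to $L$.
\end{enumerate}
In particular, $L$ is not topologically concordant to a homology boundary link.
\end{thrm}

Thus the class of links concordant to homology boundary links is not closed under passing to sublinks. We do not address whether every link with vanishing Milnor invariants is concordant to a {\em sublink} of a homology boundary link \cite{cochran87, levine89}.

Section \ref{prelim} fixes notation and recalls ribbon links and infection. In Section \ref{pro-p} we give the precise form of Theorem \ref{intro conj} and prove Lemma \ref{intro corank}. Section \ref{review} collects what we need about twisted signatures. In the first half of Section \ref{surgery} we derive an obstruction to homology cobordism, and in the second half we construct the links and prove Theorems \ref{slice thm} and \ref{main}. The proof of Theorem \ref{intro conj}, which is purely algebraic, occupies Section \ref{conj proof}.

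\section{Preliminaries}
\label{prelim}

Throughout, $n = 2q-1$ with $q \geq 1$, and $p$ is a fixed odd prime. Manifolds are oriented and topological, and links and concordances are locally flat, unless we say otherwise. All the links that we construct are smooth. We use freely the existence of normal bundles in codimension two, topological transversality, and the fact that a compact manifold and its boundary have the homotopy type of a finite simplicial pair \cite{ks, ks2, fq}. Homology has integer coefficients when none are shown.

We write $E_L$ for the exterior of a link $L$, so $\pi_L = \pi_1(E_L)$. {\em Surgery on $L$} is the closed manifold $M_L$ obtained by gluing a copy of $S^1 \times D^{n+1}$ to each boundary component of $E_L$, with $S^1 \times \{*\}$ going to a meridian and $\{*\} \times S^n$ to a longitude. When $n=1$ we use the zero-framed longitude. In that dimension the Milnor invariants of $L$ all vanish if and only if the longitudes lie in every term of the lower central series of $\pi_L$.

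The pro-$p$ completion behaves as a homology localization because of the following theorem of J. Stallings \cite{stallings}. Its last assertion holds because finite $p$-groups are nilpotent.

\begin{thrm}
\label{stallings}
A homomorphism of finitely generated groups that induces an isomorphism on $H_1$ and an epimorphism on $H_2$ induces isomorphisms on all lower central quotients. It therefore induces an isomorphism of pro-$p$ completions.
\end{thrm}

Since $H_2(X) \to H_2(\pi_1(X))$ is onto for every connected $X$, this applies to the map on fundamental groups induced by a homology equivalence.

\begin{prop}
\label{conc}
Let $L$ and $L'$ be concordant links, and if $n=1$ assume that the Milnor invariants of $L$ vanish. Then $M_L$ is homology cobordant to $M_{L'}$, and $\corank \pi_{L'} = \corank \pi_1(M_{L'})$.
\end{prop}
\begin{proof}
By Alexander duality, the inclusions of $E_L$ and $E_{L'}$ into the exterior of the concordance are homology equivalences. Gluing in $m$ copies of $S^1 \times D^{n+1} \times I$ gives the homology cobordism. If $n>1$ then $\pi_{L'} = \pi_1(M_{L'})$. If $n=1$ then, by Theorem \ref{stallings}, the longitudes of $L'$ lie in every term of the lower central series of $\pi_{L'}$. Free groups are residually nilpotent, so every homomorphism from $\pi_{L'}$ to a free group factors through $\pi_1(M_{L'})$.
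\end{proof}

When $R$ is a smoothly slice link, $W_R$ denotes the exterior of a chosen set of slice disks in $D^{n+3}$. We have $\partial W_R = M_R$, and the inclusion of a wedge of meridians into $W_R$ is a homology equivalence. In particular $H_2(\pi_1(W_R)) = 0$.

\begin{defn}
Let $R$ be a smooth link, let $J_1, \ldots, J_r$ be smooth knots in $S^{n+2}$, and let $\eta_1, \ldots, \eta_r$ be circles in $E_R$ that bound disjoint disks in $S^{n+2}$. Remove tubular neighborhoods $\eta_i \times D^{n+1}$, framed by these disks, and glue in the exteriors $E_{J_i}$ so that the meridian goes to $\eta_i \times \{*\}$ and the longitude to $\{*\} \times S^n$. The resulting manifold is again $S^{n+2}$. The image $L$ of $R$ in it is the {\em infection} of $R$ along the $\eta_i$ by the $J_i$.
\end{defn}

Any finite list of conjugacy classes in $\pi_R$ is represented by such circles: use general position if $n>1$, and crossing changes among the $\eta_i$ if $n=1$. The identification of boundaries extends to a map $E_{J_i} \to \eta_i \times D^{n+1}$. These maps give a map $E_L \to E_R$, which induces an epimorphism $\pi_L \to \pi_R$.

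The next proposition is a version of Cochran's observation that fusions of boundary links are sublinks of homology boundary links \cite{cochran87}.

\begin{prop}
\label{ribbon}
Let
$$P = \langle x_1, \ldots, x_m, y_1, \ldots, y_d \mid y_a = w_a x_{i(a)} w_a^{-1}, \ 1 \leq a \leq d \rangle,$$
where the $w_a$ are arbitrary words in the generators. There is an $m$-component ribbon link $R$ in $S^{n+2}$ such that $\pi_1(W_R) = P$, the map $\pi_R \to P$ is onto, and every infection of $R$ is a sublink of a homology boundary link.
\end{prop}
\begin{proof}
Take a trivial link whose meridians are labeled by the generators. For each $a$, join the component $y_a$ to the component $x_{i(a)}$ by a band whose core reads $w_a$. The result is a ribbon link $R$. The usual handle decomposition of its ribbon disk exterior has a 1-handle for each generator and a 2-handle for each band, and gives the stated presentation. As for all ribbon disks, $\pi_R \to P$ is onto.

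Now add $d$ trivial components with meridians $z_1, \ldots, z_d$, the $a$th one encircling the $a$th band once, so that this band reads $z_a w_a$. We obtain a ribbon link $R^+ \supset R$ with $m+d$ components, whose relations are $y_a = (z_a w_a) x_{i(a)} (z_a w_a)^{-1}$. After replacing the generator $z_a$ by $z_a w_a$, we can use these relations to eliminate the $y_a$. Hence $\pi_1(W_{R^+})$ is free of rank $m+d$. By general position, any infection $L$ of $R$ is a sublink of an infection $L^+$ of $R^+$. The composition $\pi_{L^+} \to \pi_{R^+} \to \pi_1(W_{R^+})$ is onto, so $L^+$ is a homology boundary link.
\end{proof}

\section{Free pro-$p$ groups and a corank lemma}
\label{pro-p}

\subsection{Signature identities}

Let $F = F_k$ be the free group on $x_1, \ldots, x_k$, and let $\Phi = \Phi_k$ be its pro-$p$ completion. We recall some standard facts \cite{rz}. The group $F$ is a dense subgroup of $\Phi$. An open subgroup $U \subset \Phi$ is the pro-$p$ completion of the finitely generated free group $U \cap F$, and $\Phi = UF$. We write $U_{ab}$ for its abelianization, a finitely generated free module over the $p$-adic integers $\Z_p$. If $\Psi$ is a finitely generated pro-$p$ group with Frattini subgroup $\Psi^*$, then $\Psi/\Psi^* \cong (\Z/p)^e$, and a subset generates $\Psi$ topologically if and only if it generates $\Psi/\Psi^*$. Every continuous surjection $\Psi \to \Psi$ is an automorphism.

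\begin{defn}
A {\em $p$-representation} of a group is a finite-dimensional unitary representation whose image is a finite $p$-group. For a pro-$p$ group we require continuity, and then these are all of the continuous finite-dimensional unitary representations.
\end{defn}

Give $\C[F]$ the conjugate-linear involution with $g^* = g^{-1}$. If $A$ is a Hermitian matrix over $\C[F]$ and $\theta$ is a unitary representation, then $\theta(A)$ is a complex Hermitian matrix, possibly singular, with signature $\sign \theta(A)$.

\begin{defn}
\label{independent}
A {\em step function} is a function $f: S^1 \to \Z$ that is locally constant off a finite set. We write $\delta f(\omega)$ for its jump at $\omega$ in the counterclockwise direction, and $\Var f = \sum_\omega |\delta f(\omega)|$. Step functions $f_1, \ldots, f_r$ are {\em independent} if there are $\omega_1, \ldots, \omega_r \in S^1$, generating a free abelian group of rank $r$, such that for each $i$
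\begin{enumerate}
\item $f_i$ is locally constant off $\{\pm \omega_i, \pm \omega_i^{-1}\}$, and
\item $\delta f_i(\omega_i) \neq 0$ and $\delta f_i(\omega_i) \neq \delta f_i(-\omega_i)$.
\end{enumerate}
\end{defn}

Changing the signs of some of the $f_i$ does not affect independence. The following is a slightly stronger form of Theorem \ref{intro conj}.

\begin{thrm}
\label{conj}
For each Hermitian matrix $A$ over $\C[F]$ there is a number $C(A)$, equal to zero if the entries of $A$ lie in $\C$, with the following property. Let $f_1, \ldots, f_r$ be independent step functions, let $\eta_1, \ldots, \eta_r \in \Phi$, and suppose that
\begin{equation}
\label{identity}
\sum_{i=1}^r \tr f_i(\theta(\eta_i)) = \sign \theta(A)
\end{equation}
for every $p$-representation $\theta$ of $\Phi$. Then each $\eta_i$ is conjugate in $\Phi$ to an element of $F$ of word length at most $C(A)$.
\end{thrm}
\begin{proof}
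See Section \ref{conj proof}.
\end{proof}

\subsection{The corank lemma}

\begin{defn}
Let $\Gamma$ be a group with generators $g_1, \ldots, g_s$. Its {\em basic products} are the $2^s-1$ elements $g_{i_1} \cdots g_{i_l}$ with $l \geq 1$ and $i_1 < \cdots < i_l$. A homomorphism $\varphi: \Gamma \to \Phi$ is {\em $F$-integral} if it sends every basic product to a conjugate of an element of $F$.
\end{defn}

\begin{lem}
\label{tree}
If $\varphi: \Gamma \to \Phi$ is $F$-integral, then the composition $\Gamma \to \Phi \to \Phi_{ab}$ factors through a free quotient of $\Gamma$.
\end{lem}
\begin{proof}
Define $\rho: F \to \SL_2(\Z[t_1, \ldots, t_k])$ by
$$\rho(x_j) = \begin{pmatrix} 1+t_j^2 & t_j \\ t_j & 1 \end{pmatrix}.$$
The matrices in $\SL_2(\Z_p[[t_1, \ldots, t_k]])$ with constant term $I$ form a pro-$p$ group, so $\rho$ extends continuously to $\Phi$. Suppose that $g \in \Phi$ has class $(a_1, \ldots, a_k)$ in $\Phi_{ab} = \Z_p^k$. The linear term of $\rho(g)$ is additive and continuous in $g$, so it equals $\left( \sum a_j t_j \right) \left( \begin{smallmatrix} 0&1 \\ 1&0 \end{smallmatrix} \right)$. As $\det \rho(g) = 1$,
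\begin{equation}
\label{trace}
\tr \rho(g) = 2 - \det(\rho(g) - I) = 2 + \Big( \sum_j a_j t_j \Big)^2 + (\text{terms of degree} \geq 3).
\end{equation}

For a representation of $\Gamma$ in $\SL_2$ of a commutative ring, the trace of any element is a polynomial with integer coefficients in the traces of the basic products \cite{horowitz}. By hypothesis the basic products have traces in $\Z[t_1, \ldots, t_k]$ under $\rho\varphi$. Hence $\tr \rho\varphi(g) \in \Z[t_1, \ldots, t_k]$ for all $g \in \Gamma$.

Let $K$ be the subfield of the fraction field of $\Z_p[[t_1, \ldots, t_k]]$ generated by the $t_j$ and the entries of the $\rho\varphi(g_i)$. It is a finitely generated extension of $\Q(t_1, \ldots, t_k)$. The discrete valuation $-\deg$ of the latter field, where $\deg$ is total degree, extends to a discrete valuation of $K$: take the Gauss extension over a transcendence basis, and then any extension to the remaining finite extension. Thus $\Gamma$ acts without inversions on the tree of $\SL_2(K)$, and the trace of an element that fixes a vertex has nonnegative valuation \cite[II.1]{serre}. Such a trace is a polynomial of degree at most zero. By \eqref{trace}, every element of $\Gamma$ that fixes a vertex maps to zero in $\Phi_{ab}$.

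The quotient of $\Gamma$ by the subgroup generated by the vertex stabilizers is the fundamental group of the quotient graph \cite[I.5.4]{serre}. This is the required free group.
\end{proof}

We can now prove Lemma \ref{intro corank}, which we restate.

\begin{lem}
\label{corank}
Let $\varphi: \Gamma \to \Phi$ be $F$-integral and let $\Psi$ be the closure of $\varphi(\Gamma)$. If $\Psi/\Psi^* \cong (\Z/p)^e$ then $\corank \Gamma \geq e$. In particular, if $\varphi(\Gamma)$ is nonabelian then $\corank \Gamma \geq 2$.
\end{lem}
\begin{proof}
Since $\Psi^*$ is open in $\Psi$, there is an open normal subgroup $H$ of $\Phi$ with $H \cap \Psi \subset \Psi^*$. Put $U = \Psi H$. There is an epimorphism
$$U \to U/H = \Psi/(H \cap \Psi) \to \Psi/\Psi^*,$$
and its restriction to $\varphi(\Gamma)$ is still onto.

Let $b$ be a basic product and write $\varphi(b) = g w g^{-1}$ with $w \in F$. Write $g = uf$ with $u \in U$ and $f \in F$. Then $u^{-1} \varphi(b) u = f w f^{-1}$ lies in $U \cap F$. So $\varphi: \Gamma \to U$ is $(U \cap F)$-integral. By Lemma \ref{tree}, applied to $U$, the epimorphism $\Gamma \to U_{ab} \to (\Z/p)^e$ factors through a free quotient of $\Gamma$, whose rank must be at least $e$. Finally, $\Psi$ is abelian if $e \leq 1$.
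\end{proof}

We will apply the lemma to the following group. The use of the Alexander module for this purpose goes back to J. Hillman's ribbon link that is not a homology boundary link \cite{hillman}.

\begin{lem}
\label{B}
The group $B = \langle x, y, z \mid y = w x w^{-1} \rangle$, where $w = x y^{-1} z^2$, has corank one.
\end{lem}
\begin{proof}
The abelianization of $B$ is free abelian on $s = [x] = [y]$ and $t = [z]$. Put $\mathcal{R} = \Z[s^{\pm 1}, t^{\pm 1}]$, and let $\mathcal{A}$ be the tensor product over $\Z[B]$ of $\mathcal{R}$ with the augmentation ideal of $B$. By Fox calculus, $\mathcal{A}$ is the quotient of $\mathcal{R}^3$ by the vector
$$\left( 1 - s + t^2, \ \ s-2, \ \ (1-s)(1+t) \right).$$
Its entries have no common factor, so $\mathcal{A}$ is torsion-free of rank two. An epimorphism $B \to F_2$ would be an isomorphism on abelianizations, and would induce an epimorphism $\mathcal{A} \to \mathcal{R}^2$. The kernel would be torsion and therefore zero. But all three entries vanish at $(s,t) = (2,-1)$, so the specialization $\mathcal{A} \otimes_{\mathcal{R}} \Q$ at this point has dimension three. Hence $\mathcal{A} \not\cong \mathcal{R}^2$.
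\end{proof}

\section{Review of twisted signatures}
\label{review}

The material in this section is standard; compare \cite{levine94, friedl}. We include short proofs because we work with topological manifolds.

Let $W$ be a compact manifold of dimension $2q+2$ and let $\theta$ be a finite-dimensional unitary representation of $\pi_1(W)$. The intersection form on $H_{q+1}(W; \theta)$, multiplied by $\sqrt{-1}$ if $q$ is even, is Hermitian. We denote its signature by $\sigma(W, \theta)$, or by $\sigma(W)$ if $\theta$ is trivial of dimension one. It is additive under direct sums of representations. By Novikov additivity, it is also additive when manifolds are glued along components of their boundaries.

\begin{lem}
\label{acyclic}
If $(X,Y)$ is a finite CW pair with $H_*(X,Y) = 0$, then $H_*(X,Y;\theta) = 0$ for every $p$-representation $\theta$ of $\pi_1(X)$.
\end{lem}
\begin{proof}
Let $Q$ be the image of $\theta$. The module $(\Z/p)[Q]$ has a finite filtration with trivial quotients, so $H_*(X,Y;(\Z/p)[Q]) = 0$. The groups $H_*(X,Y;\Z[Q])$ are finitely generated, hence finite. So $H_*(X,Y;\C[Q]) = 0$, and $\theta$ is a summand of a multiple of $\C[Q]$.
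\end{proof}

\begin{lem}
\label{closed}
If $N$ is closed and $\theta$ has finite image, then $\sigma(N,\theta) = \sigma(N) \dim \theta$.
\end{lem}
\begin{proof}
Let $Q$ be the image of $\theta$. The difference of the two sides defines a homomorphism $\Omega^{\rm top}_{2q+2}(BQ) \to \Z$ that vanishes on the bordism group of a point. The reduced bordism group is torsion, since $Q$ is finite.
\end{proof}

\begin{lem}
\label{matrix}
Given $W$ and a homomorphism $\alpha: \pi_1(W) \to F$, there is a Hermitian matrix $A$ over $\C[F]$ such that $\sigma(W, \theta\alpha) = \sign \theta(A)$ for every finite-dimensional unitary representation $\theta$ of $F$.
\end{lem}
\begin{proof}
Replace $(W, \partial W)$ by a finite simplicial pair with ordered vertices, and choose a relative fundamental cycle. There is a matrix $D$ over $\Z[F]$ such that $\theta(D)$ is the coboundary on twisted relative $(q+1)$-cochains. The Alexander--Whitney formula, evaluated on the fundamental cycle, similarly gives a matrix over $\Z[F]$ for the cup product pairing on these cochains. Multiply the latter matrix by $\sqrt{-1}$ if $q$ is even, and let $S$ be its Hermitian part. On cocycles, $\theta(S)$ is the pullback of the Hermitian cup product form on cohomology. So $\sigma(W,\theta\alpha)$ is the signature of $\theta(S)$ on $\ker \theta(D)$. Put
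$$A = \begin{pmatrix} S & D^* \\ D & 0 \end{pmatrix}.$$
The second summand $\mathcal{I}$ is isotropic for $\theta(A)$, so $\theta(A)$ has the same signature as the induced form on $\mathcal{I}^\perp/\mathcal{I}$. That form is $\theta(S)$ on $\ker \theta(D)$.
\end{proof}

We also need knots with prescribed signatures. For an odd prime $\ell$, define a step function $f^\ell$ as follows. If $q$ is odd, set
$$f^\ell(\omega) = \begin{cases} 2 & \text{if } 2\ell\,|1-\omega|^2 > 1, \\ 0 & \text{otherwise.} \end{cases}$$
If $q$ is even, set
$$f^\ell(\omega) = \begin{cases} 2 \sgn(\operatorname{Im} \omega) & \text{if } 4\ell\,(\operatorname{Im} \omega)^2 > 1, \\ 0 & \text{otherwise.} \end{cases}$$

\begin{lem}
\label{primes}
If $\ell_1, \ldots, \ell_r$ are distinct odd primes, then $f^{\ell_1}, \ldots, f^{\ell_r}$ are independent.
\end{lem}
\begin{proof}
If $q$ is odd then $f^{\ell_i}$ jumps exactly at $\omega_i^{\pm 1}$, where $\omega_i + \omega_i^{-1} = 2 - 1/(2\ell_i)$. If $q$ is even then it jumps exactly at $\pm \omega_i^{\pm 1}$, where $\omega_i^2 + \omega_i^{-2} = 2 - 1/\ell_i$, and the jumps at $\omega_i$ and $-\omega_i$ are opposite. In both cases, an extension of the $\ell_i$-adic valuation to $\overline{\Q}$ is nonzero on $\omega_i$ and zero on $\omega_j$ for $j \neq i$. Hence the $\omega_i$ satisfy no multiplicative relation.
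\end{proof}

Recall that a link $L$ in $S^3$ is {\em $(h)$-solvable} if $M_L$ bounds an {\em $(h)$-solution} \cite{cot, harvey08}. For our purposes this is a compact spin 4-manifold $W$ such that $H_1(M_L) \to H_1(W)$ is an isomorphism and $H_2(W)$ has a basis of the following kind. It consists of pairs of embedded surfaces with trivial normal bundles; the two surfaces in a pair meet transversely in one point; there are no other intersections; and the fundamental group of each surface maps into the derived subgroup $\pi_1(W)^{(h)}$.

\begin{lem}
\label{knots}
For each odd prime $\ell$ there are a smooth knot $J^\ell \subset S^{n+2}$ and a compact manifold $W^\ell$ with boundary $M_{J^\ell}$, such that $\pi_1(W^\ell) \cong \Z$ is generated by the meridian and
$$\sigma(W^\ell, \omega) = \pm f^\ell(\omega)$$
for all roots of unity $\omega$ of $p$-power order. Here $\omega$ also denotes the character sending the meridian to $\omega$, and the sign does not depend on $\omega$. If $n=1$ then $W^\ell$ is a $(0)$-solution.
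\end{lem}
\begin{proof}
For $n=1$ take a knot with Seifert matrix $\left( \begin{smallmatrix} 1&1 \\ 0&2\ell \end{smallmatrix} \right)$. Away from the roots of the Alexander polynomial, its Levine--Tristram signature is $f^\ell$. Its Arf invariant is zero, so it has a $(0)$-solution with fundamental group $\Z$. This has signature zero, so up to sign its twisted signatures are the Levine--Tristram signatures; see \cite{cot, cot2}.

Let $q \geq 2$. Let $U \subset S^{2q+1}$ be the unknot, with $E_U = S^1 \times D^{2q}$ and standard disk exterior $W_U = S^1 \times D^{2q+1}$. Consider the $(-1)^{q+1}$-quadratic form over $\Z[t^{\pm 1}]$ given by
$$\psi = \begin{pmatrix} 1 & 1 \\ 0 & \ell(1-t) \end{pmatrix} \ \text{ for $q$ odd}, \qquad \psi = \begin{pmatrix} t-1 & 1 \\ 0 & \ell(t-1) \end{pmatrix} \ \text{ for $q$ even}.$$
Wall's construction \cite[Theorem 5.8]{wall}, which does not require the form to be nonsingular (see \cite[\S 1]{cappell-shaneson}), attaches two $(q+1)$-handles along $E_U$ to produce a normal cobordism with kernel form $\psi$. Attaching the same handles to $D^{2q+2}$ gives a $q$-connected parallelizable manifold with quadratic form $\psi|_{t=1}$. This form is hyperbolic, so the boundary is diffeomorphic to $S^{2q+1}$ \cite{km}. Let $J^\ell$ be the image of $U$ in this sphere, and let $W^\ell$ be $W_U$ with the two handles attached. Its intersection form is $\psi + (-1)^{q+1}\psi^*$, that is,
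$$\begin{pmatrix} 2 & 1 \\ 1 & \ell(2-t-t^{-1}) \end{pmatrix} \qquad \text{or} \qquad \begin{pmatrix} t-t^{-1} & 1 \\ -1 & \ell(t-t^{-1}) \end{pmatrix}.$$
At $t=\omega$ the associated Hermitian matrices have determinants $2\ell|1-\omega|^2 - 1$ and $4\ell(\operatorname{Im}\omega)^2 - 1$. Together with the signs of the diagonal entries, this gives the formula.
\end{proof}

\section{Surgery on links and signature invariants}
\label{surgery}

\subsection{An obstruction to homology cobordism}

\begin{defn}
Let $M$ be a closed connected $(n+2)$-manifold. A {\em marked filling} of $M$ consists of a compact connected manifold $W$ with $\partial W = M$, elements $\eta_1, \ldots, \eta_r$ of $P = \pi_1(W)$, and independent step functions $f_1, \ldots, f_r$, such that
\begin{enumerate}
\item $H_1(M) \to H_1(W)$ is an isomorphism and $H_2(P) = 0$, and
\item $\sigma(W, \theta) = \sum_i \tr f_i(\theta(\eta_i))$ for every $p$-representation $\theta$ of $P$.
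\end{enumerate}
\end{defn}

By (1) and Theorem \ref{stallings}, the map $\pi_1(M) \to P$ induces an isomorphism of pro-$p$ completions.

\begin{lem}
\label{gluing}
Let $N = W \cup V \cup W'$ be a closed $(2q+2)$-manifold, where $V$ is a homology cobordism from $\partial W$ to $\partial W'$ and each piece has the orientation of $N$. Then
$$\sigma(W,\theta) + \sigma(W',\theta) = \sigma(N) \dim \theta$$
for every $p$-representation $\theta$ of $\pi_1(N)$.
\end{lem}
\begin{proof}
By Lemma \ref{acyclic} all of $H_{q+1}(V;\theta)$ comes from $\partial V$, so $\sigma(V,\theta) = 0$. Now apply additivity and Lemma \ref{closed}.
\end{proof}

\begin{thrm}
\label{obstruction}
Let $(W, \eta_i, f_i)$ be a marked filling of $M$. Suppose that $M'$ is homology cobordant to $M$ and that there is an epimorphism $\alpha: \pi_1(M') \to F_k$. Then there is a homomorphism $\varphi: P \to \Phi_k$ with dense image such that each $\varphi(\eta_i)$ is conjugate to an element of $F_k$.
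\end{thrm}
\begin{proof}
Let $V$ be the homology cobordism, and represent $\alpha$ by a map from $M'$ to a wedge of $k$ circles. We first show that this map is null-bordant. The group
$$\Omega^{\rm top}_{n+2}\Big( \bigvee^k S^1 \Big) = \Omega^{\rm top}_{n+2} \oplus \big( \Omega^{\rm top}_{n+1} \big)^k$$
injects into the product of $k$ copies of $\Omega^{\rm top}_{n+2}(S^1)$ under the projections to the circles. Each of the resulting maps $M' \to S^1$ extends over $W \cup V$, because $H^1(W \cup V) \to H^1(M')$ is an isomorphism. Hence $M'$ bounds a compact connected manifold $W'$ over which $\alpha$ extends, with values in $F_k$.

By Theorem \ref{stallings}, the inclusions identify the pro-$p$ completions of $\pi_1(M')$, $\pi_1(V)$, $\pi_1(M)$, and $P$. The completion of $\alpha$ maps this group onto $\Phi_k$. We obtain a homomorphism $\varphi: P \to \Phi_k$ with dense image. By van Kampen's Theorem, $\varphi$ and $\alpha$ extend to a homomorphism $\pi_1(N) \to \Phi_k$, where $N = W \cup V \cup W'$ is oriented compatibly with $W$.

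Let $A'$ be the matrix over $\C[F_k]$ given by Lemma \ref{matrix} for $W'$. For every $p$-representation $\theta$ of $\Phi_k$, Lemma \ref{gluing} gives
$$\sum_i \tr f_i(\theta(\varphi(\eta_i))) = -\sign \theta(A') + \sigma(N) \dim \theta.$$
The right side is $\sign \theta(A)$, where $A$ is the block sum of $-A'$ with a real diagonal matrix of signature $\sigma(N)$. The result follows from Theorem \ref{conj}.
\end{proof}

\subsection{Constructing and distinguishing the links}

The 4-manifold version of the next construction is the usual one for computing the effect of infection on signatures \cite{cot2, harvey08, heck}.

\begin{prop}
\label{filling}
Let $R$ be a smoothly slice link and put $P = \pi_1(W_R)$. Let $L$ be the infection of $R$ along $\eta_1, \ldots, \eta_r$ by $J^{\ell_1}, \ldots, J^{\ell_r}$, where the $\ell_i$ are distinct odd primes. Then $M_L$ has a marked filling $(W_L, \eta_i, \pm f^{\ell_i})$ with $\pi_1(W_L) = P$. If $n=1$ then the Milnor invariants of $L$ vanish, and $L$ is $(h)$-solvable provided that all $\eta_i$ lie in $P^{(h)}$.
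\end{prop}
\begin{proof}
Form $W_L$ from $W_R$ and the $W^{\ell_i}$ by identifying $\eta_i \times D^{n+1} \subset \partial W_R$ with the copy of $S^1 \times D^{n+1}$ in $\partial W^{\ell_i}$ added by surgery. Then $\partial W_L = M_L$. Each inclusion $S^1 \times D^{n+1} \to W^{\ell_i}$ is an isomorphism on fundamental groups, so $\pi_1(W_L) = P$. Both $H_1(M_L)$ and $H_1(W_L)$ are free abelian on the meridians, and $H_2(P) = 0$.

Let $\theta$ be a $p$-representation of $P$. Lemma \ref{acyclic}, applied to a wedge of meridians in $W_R$, shows that $H_{q+1}(W_R;\theta) = 0$. We also have $H_{q+1}(\eta_i;\theta) = 0$. The map $H_q(\eta_i;\theta) \to H_q(W^{\ell_i};\theta)$ is injective: it is an isomorphism if $q=1$, and its domain is zero otherwise. The Mayer--Vietoris sequence therefore gives
$$H_{q+1}(W_L;\theta) = \bigoplus_i H_{q+1}(W^{\ell_i};\theta).$$
The sum is orthogonal because the $W^{\ell_i}$ are disjoint. On $\pi_1(W^{\ell_i})$, the representation $\theta$ splits into the characters given by the eigenvalues of $\theta(\eta_i)$. So Lemma \ref{knots} gives $\sigma(W_L,\theta) = \sum_i \pm \tr f^{\ell_i}(\theta(\eta_i))$, with signs that do not depend on $\theta$. These functions are independent by Lemma \ref{primes}.

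Let $n=1$. The longitudes of $L$ die in $P$, and $\pi_L \to P$ is an isomorphism on lower central quotients by Theorem \ref{stallings}. Hence the Milnor invariants vanish. The spin structure of $W^{\ell_i}$ can be chosen to agree with that of $W_R \subset D^4$ along $\eta_i$, so $W_L$ is spin. The surfaces in the $(0)$-solutions $W^{\ell_i}$ form a basis of $H_2(W_L)$, and their fundamental groups map to the subgroups generated by the $\eta_i$. So $W_L$ is an $(h)$-solution if all $\eta_i$ lie in $P^{(h)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{slice thm}]
Choose a finite generating set for $\pi_R$, and apply Proposition \ref{filling} with curves $\eta_i$ representing the basic products. Suppose that $L'$ is concordant to $L$ and $\corank \pi_{L'} = k$. By Proposition \ref{conc} and Theorem \ref{obstruction}, there is a homomorphism $P \to \Phi_k$ with dense image such that the composition $\pi_R \to P \to \Phi_k$ is $F_k$-integral. This composition also has dense image, since $\pi_R \to P$ is onto on abelianizations. Lemma \ref{corank} gives $k \leq \corank \pi_R$. Taking $L' = L$ and using the epimorphism $\pi_L \to \pi_R$, we see that $\corank \pi_L = \corank \pi_R$.
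\end{proof}

We now define the examples of Theorem \ref{main}. Fix two words $u$ and $v$ that represent noncommuting elements of the derived subgroup $F_2^{(h)}$.

\begin{defn}
\label{P}
Let $P$ be the group with generators $x_1, \ldots, x_m$ and $y_{ij}, y'_{ij}$ for $1 \leq i < j \leq m$, and with relations
$$y_{ij} = w_{ij} x_i w_{ij}^{-1}, \qquad y'_{ij} = w_{ij} x_j w_{ij}^{-1},$$
where
$$w_{ij} = u(x_i,x_j) \, u(y_{ij},y'_{ij})^{-1} \, v(x_i,x_j)^2.$$
\end{defn}

In $P$ we have $u(y_{ij},y'_{ij}) = w_{ij} u(x_i,x_j) w_{ij}^{-1}$. Hence there are homomorphisms from the group $B$ of Lemma \ref{B},
$$\beta_{ij}: B \to P^{(h)}, \qquad x \mapsto u(x_i,x_j), \quad y \mapsto u(y_{ij},y'_{ij}), \quad z \mapsto v(x_i,x_j).$$

\begin{defn}
\label{L}
Let $R$ be the ribbon link given by Proposition \ref{ribbon} for this presentation. Let $\eta_1, \ldots, \eta_r$, where $r = 7\binom{m}{2}$, be curves in $E_R$ that represent the images in $P$ of the seven basic products of $x,y,z$ under all the $\beta_{ij}$. For distinct odd primes $\ell_1, \ldots, \ell_r$, let $L$ be the infection of $R$ along the $\eta_i$ by the $J^{\ell_i}$.
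\end{defn}

\begin{thrm}
\label{manifolds}
Let $L$ be as in Definition \ref{L}.
\begin{enumerate}
\item[(i)] If $M'$ is homology cobordant to $M_L$, then $\corank \pi_1(M') = 1$.
\item[(ii)] If $L^*$ is constructed in the same way from a disjoint set of primes $\ell_i^*$, then $M_L$ and $M_{L^*}$ are not homology cobordant.
\end{enumerate}
\end{thrm}
\begin{proof}
(i) The corank is at least one because $H_1(M') = \Z^m$. Suppose that $\pi_1(M')$ maps onto $F_2$. By Proposition \ref{filling} and Theorem \ref{obstruction}, there is a homomorphism $\varphi: P \to \Phi_2$ with dense image such that every $\varphi\beta_{ij}$ is $F_2$-integral.

The $x_i$ generate the abelianization of $P$, so some pair $\varphi(x_i), \varphi(x_j)$ with $i<j$ generates $\Phi_2/\Phi_2^* = (\Z/p)^2$. The endomorphism of $\Phi_2$ that sends the standard generators to this pair is onto, and is therefore an automorphism. It sends $u$ and $v$ to $\varphi\beta_{ij}(x)$ and $\varphi\beta_{ij}(z)$, so these elements do not commute. Lemma \ref{corank} now gives $\corank B \geq 2$, contradicting Lemma \ref{B}.

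(ii) Suppose that $V$ is a homology cobordism between them, and put $N = W_L \cup V \cup W_{L^*}$. By Theorem \ref{stallings}, the generators $x_1, \ldots, x_m$ identify the pro-$p$ completion of $\pi_1(W_L) = P$ with $\Phi_m$, and the map $P \to \Phi_m$ extends over $\pi_1(N)$. Let $\eta_i, \eta_i^* \in \Phi_m$ be the images of the marked elements of the two fillings. Lemma \ref{gluing} gives
$$\sum_i \pm \tr f^{\ell_i}(\theta(\eta_i)) + \sum_i \pm \tr f^{\ell_i^*}(\theta(\eta_i^*)) = \sigma(N) \dim \theta$$
for all $p$-representations $\theta$ of $\Phi_m$. The $2r$ step functions are independent by Lemma \ref{primes}, and the right side is $\sign\theta(A)$ for a matrix $A$ with entries in $\C$. By Theorem \ref{conj}, every $\eta_i$ is trivial in $\Phi_m$. But one of them is conjugate to $u(x_1,x_2) \neq 1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take the links of Definition \ref{L} for infinitely many disjoint sets of primes. Part (i) follows from Proposition \ref{ribbon}, and part (ii) from Proposition \ref{filling}. By Proposition \ref{conc} and Theorem \ref{manifolds}, part (iii) holds and no two of the links are concordant.
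\end{proof}

\begin{remark}
The presentation of $B$ itself has the form required in Proposition \ref{ribbon}, with $m=2$ and $d=1$. Infect the corresponding ribbon link along the seven basic products. By Theorem \ref{obstruction} and Lemmas \ref{corank} and \ref{B}, the result is not concordant to a homology boundary link. So it is enough to delete one component from a three-component homology boundary link.
\end{remark}

\begin{remark}
The corank of a 3-manifold group is the {\em cut number} of the manifold. Harvey \cite{harvey02} found closed 3-manifolds with arbitrary first Betti number and cut number one; in those examples a nilpotent quotient already obstructs an epimorphism to $F_2$. For $n=1$, the group $\pi_1(M_L)$ of Theorem \ref{manifolds} has the same lower central quotients as $F_m$, and yet the cut number is one throughout the homology cobordism class of $M_L$.
\end{remark}

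\section{Proof of the conjugacy theorem}
\label{conj proof}

It remains to prove Theorem \ref{conj}. An element of $\Phi$ determines a cycle with $p$-adic coefficients in each finite $p$-cover of a wedge of circles to which it lifts. We show that for the $\eta_i$ these cycles have integer coefficients and uniformly bounded length, and then pass to the limit. The integrality step is a version of the periodicity arguments of \cite{co93} and \cite{chako}.

\subsection{Schreier graphs}

For an open subgroup $U \subset \Phi$, let $X_U$ be the finite graph with vertices the cosets $Ug$, and with an edge labeled $x_j$ from $Ug$ to $Ugx_j$ for each $j$. Its fundamental group is $U \cap F$, so
$$U_{ab} = H_1(X_U;\Z_p)$$
is the group of 1-cycles in $X_U$ with coefficients in $\Z_p$. We write $[g]_U$ for the cycle given by $g \in U$, and $z(e)$ for the coefficient of the edge $e$ in a cycle $z$. If $z$ has integer coefficients we call it {\em integral}, and put $\|z\| = \sum_e |z(e)|$. The following facts are immediate for elements of $F$, and follow in general from $\Phi = UF$ and continuity.
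\begin{enumerate}
\item[(a)] If $g \in U' \subset U$, the projection $X_{U'} \to X_U$ sends $[g]_{U'}$ to $[g]_U$.
\item[(b)] A closed path that starts at $Ug$ and reads $w \in F$ represents $[gwg^{-1}]_U$.
\item[(c)] If $H$ is open and normal, then $\Phi/H$ acts on $X_H$ on the left, freely on vertices and edges, and $g \cdot [g']_H = [gg'g^{-1}]_H$.
\end{enumerate}

Let $H$ be open and normal. A function $\kappa$ from the edges of $X_H$ to $S^1$ defines a unitary representation $\theta_\kappa$ of $F$, whose matrices are indexed by the vertices. The row of $\theta_\kappa(x_j)$ indexed by $Hg$ has one nonzero entry. It lies in the column $Hgx_j$ and is the value of $\kappa$ on the corresponding edge. Up to conjugation by a diagonal unitary matrix, $\theta_\kappa$ depends only on the character of $H_1(X_H;\Z)$ defined by $\kappa$. If that character is the restriction of a continuous character $\chi$ of $H$, then $\theta_\kappa$ is equivalent to the restriction to $F$ of the $p$-representation $\operatorname{Ind}_H^\Phi \chi$.

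Suppose that $A$ is an $s \times s$ matrix and that the elements of $F$ occurring in it have length at most $D$. Put
$$C_0 = 8sD(2k)^D, \qquad C(A) = kC_0.$$
If the entries of $A$ lie in $\C$ we take $D=0$. What matters in the next lemma is that $C_0$ does not depend on $H$.

\begin{lem}
\label{variation}
Fix $\kappa$ and an edge $e$ of $X_H$. For $t \in S^1$, let $\kappa_t$ be obtained by multiplying $\kappa(e)$ by $t$. Then $t \mapsto \sign \theta_{\kappa_t}(A)$ is a step function of variation at most $C_0$.
\end{lem}
\begin{proof}
The entries of $A_t = \theta_{\kappa_t}(A)$ are Laurent polynomials in $t$ with exponents in $[-D,D]$. A row can depend on $t$ only if a path of length at most $D$ starting at its vertex traverses $e$. There are at most $c = 2s(2k)^D$ such rows.

Let $d$ be the rank of $A_t$ over $\C(t)$, and let $\Delta(t)$ be a nonzero $d \times d$ minor. Its exponents lie in $[-cD,cD]$, so it has at most $2cD$ zeros on $S^1$, counted with multiplicity. Away from these zeros the rank is $d$ and the signature is locally constant. Suppose that $A_{t_0}$ has rank $d - \nu$. Then the $d \times d$ submatrix defining $\Delta$ has nullity at least $\nu$ at $t_0$, so $\Delta$ vanishes there to order at least $\nu$. For $t \neq t_0$ near $t_0$, the $d-\nu$ nonzero eigenvalues keep their signs and exactly $\nu$ further eigenvalues are nonzero. So the jump at $t_0$ is at most $2\nu$ in absolute value. The variation is therefore at most $4cD = C_0$.
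\end{proof}

\subsection{Integrality and a uniform bound}

From now on assume \eqref{identity}. In this subsection we fix an open normal subgroup $H$ and put $Q = \Phi/H$. Let $o_i$ be the order of $\eta_i$ in $Q$ and let $z_i = [\eta_i^{o_i}]_H$. The cycle $z_i$ is fixed by $\eta_i$. Let
$$Z_i = \{ g \cdot z_i \mid g \in Q/\langle \eta_i \rangle \},$$
regarded as a set with multiplicities. Define
$$\tilde f_i(\xi) = \sum_{\omega^{o_i} = \xi} f_i(\omega), \qquad \xi_i = \omega_i^{o_i},$$
with $\omega_i$ as in Definition \ref{independent}. Since $o_i$ is odd and $\omega_i$ is not a root of unity, the map $\omega \mapsto \omega^{o_i}$ takes $\{\pm\omega_i^{\pm 1}\}$ bijectively to $\{\pm \xi_i^{\pm 1}\}$, and $\delta \tilde f_i(\pm \xi_i) = \delta f_i(\pm \omega_i)$. So the $\tilde f_i$ are independent, with the $\xi_i$ in place of the $\omega_i$.

Let $\Lambda \subset H_{ab}$ be the subgroup generated, as an abstract group, by $H_1(X_H;\Z)$ and all the $Z_i$. It is free abelian of finite rank. On the torus $T = \operatorname{Hom}(\Lambda, S^1)$ define
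$$G(\chi) = \sum_i \sum_{z \in Z_i} \tilde f_i(\chi(z)), \qquad S(\chi) = \sign \theta_\kappa(A),$$
where $\kappa$ is any function on edges that induces the restriction of $\chi$ to $H_1(X_H;\Z)$.

\begin{lem}
\label{torus}
There is a nonzero $\Delta \in \C[\Lambda]$ such that $G = S$ on $O = \{ \chi \in T \mid \chi(\Delta) \neq 0 \}$.
\end{lem}
\begin{proof}
Choose $\kappa$ to be $1$ on a fixed maximal tree. Then $\theta_\kappa(A)$ is the specialization at $\chi$ of a fixed matrix over $\C[\Lambda]$. Let $\Delta$ be the product of a nonzero minor of maximal size of this matrix with the elements $z - \xi \in \C[\Lambda]$, for all $i$, all nonzero $z \in Z_i$, and all $\xi \in \{\pm\xi_i^{\pm 1}\}$. Both $G$ and $S$ are locally constant on the open set $O$.

Let $\chi$ be a continuous character of $H$ and let $\theta = \operatorname{Ind}_H^\Phi \chi$. The matrix $\theta(\eta_i)$ is monomial, with one cycle of length $o_i$ for each $g \in Q/\langle \eta_i \rangle$. The product of the entries along this cycle is $\chi(g \eta_i^{o_i} g^{-1}) = \chi(g \cdot z_i)$, and the corresponding eigenvalues are the $o_i$th roots of this number. So \eqref{identity} says that $G(\chi|_\Lambda) = S(\chi|_\Lambda)$. The characters $\chi|_\Lambda$ form a subgroup of $T$ that separates the points of $\Lambda$, and such a subgroup is dense. Hence $G=S$ on $O$.
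\end{proof}

We compare $G$ and $S$ along circles in $T$. Given $\chi \in T$ and a homomorphism $\lambda: \Lambda \to \Z$, put
$$\chi_t(z) = \chi(z)\, t^{\lambda(z)} \qquad (t \in S^1).$$
If $\chi \in O$ then $\chi_t \in O$ for all but finitely many $t$. Let $\Omega \subset S^1$ be the countable group generated by the $\xi_i$ and all roots of unity. Call $\chi$ {\em generic} if $\chi(z) \notin \Omega$ for every nonzero $z \in \Lambda$. Almost every $\chi \in T$ is generic and lies in $O$. The next lemma says that the jumps of the terms of $G$ do not cancel along a generic circle.

\begin{lem}
\label{jumps}
Let $\chi$ be generic. Suppose that $z \in Z_i$ has multiplicity $\mu$, that $\lambda(z) \neq 0$, and that $\chi_{t_0}(z) = \zeta\xi_i$ for a root of unity $\zeta$. If $z' \in Z_j$ satisfies $\lambda(z') \neq 0$ and $\chi_{t_0}(z') \in \{\pm\xi_j^{\pm 1}\}$, then $j=i$ and $z'=z$. Consequently the jump of $t \mapsto G(\chi_t)$ at $t_0$ is
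$$\sgn(\lambda(z)) \cdot \mu \cdot \delta \tilde f_i(\zeta\xi_i).$$
\end{lem}
\begin{proof}
Put $y = \lambda(z')z - \lambda(z)z'$. Then $\lambda(y) = 0$, so
$$\chi(y) = \chi_{t_0}(y) = \zeta' \, \xi_i^{\lambda(z')} \, \xi_j^{\pm\lambda(z)}$$
for some root of unity $\zeta'$. Genericity forces $y=0$, so this product equals $1$. Since $\xi_1, \ldots, \xi_r$ satisfy no multiplicative relation, $j=i$ and $\lambda(z') = \pm\lambda(z)$. Then $y=0$ gives $z' = \pm z$. Now $z' = g \cdot z$ for some $g \in Q$. As $g$ has odd order and $z \neq 0$, we cannot have $g \cdot z = -z$. Hence $z' = z$. It follows that the only terms of $G(\chi_t)$ that can jump at $t_0$ are the $\mu$ copies of $\tilde f_i(\chi_t(z))$.
\end{proof}

\begin{lem}
\label{integral}
Every $z \in Z_i$ is integral.
\end{lem}
\begin{proof}
Suppose not. Then $z$ is nonzero in the finitely generated group $\Lambda/H_1(X_H;\Z)$. So there is a character $\psi \in T$ of finite order that is trivial on $H_1(X_H;\Z)$ and has $\zeta = \psi(z) \neq 1$. Choose $\lambda$ with $\lambda(z) > 0$, and choose a generic $\chi$ such that both $\chi$ and $\psi\chi$ lie in $O$. Note that $\psi\chi$ is also generic. Since $S$ depends only on the restriction of a character to $H_1(X_H;\Z)$,
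$$G(\chi_t) = S(\chi_t) = S(\psi\chi_t) = G(\psi\chi_t)$$
for all but finitely many $t$. Choose $t_0$ with $\chi_{t_0}(z) = \xi_i$. Comparing the jumps at $t_0$ by Lemma \ref{jumps}, we find that
$$\delta \tilde f_i(\zeta\xi_i) = \delta \tilde f_i(\xi_i) \neq 0.$$
Thus $\zeta\xi_i \in \{\pm\xi_i^{\pm 1}\}$. As $\xi_i$ is not a root of unity, $\zeta = -1$. This contradicts (2) of Definition \ref{independent}.
\end{proof}

In particular, $\Lambda = H_1(X_H;\Z)$.

\begin{lem}
\label{edge}
For every $i$ and every edge $e$ of $X_H$, we have $\sum_{z \in Z_i} |z(e)| \leq C_0$.
\end{lem}
\begin{proof}
Define $\lambda: \Lambda \to \Z$ by $\lambda(z) = z(e)$, and choose a generic $\chi \in O$. If $\kappa$ induces $\chi$, then the function $\kappa_t$ of Lemma \ref{variation} induces $\chi_t$. So $t \mapsto G(\chi_t)$ has variation at most $C_0$, by Lemmas \ref{variation} and \ref{torus}.

On the other hand, let $z \in Z_i$ have multiplicity $\mu$ and $z(e) \neq 0$. There are $|z(e)|$ points $t_0$ with $\chi_{t_0}(z) = \xi_i$. By Lemma \ref{jumps}, $G(\chi_t)$ jumps by at least $\mu$ in absolute value at each of them, and distinct cycles $z$ give distinct points. Adding these jumps proves the inequality.
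\end{proof}

\begin{prop}
\label{bounded}
Let $U = \langle \eta_i \rangle H$. Then the cycle $c = [\eta_i]_U$ is integral and $\|c\| \leq C(A)$.
\end{prop}
\begin{proof}
The graph $X_U$ is the quotient of $X_H$ by the cyclic group $\langle \eta_i \rangle \subset Q$, which has order $o_i$, acts freely on edges, and fixes $z_i$. If the edge $e$ projects to $\bar e$, the coefficient of $\bar e$ in the projection of $z_i$ is therefore $o_i z_i(e)$. By (a), this projection is $o_i c$. So $c(\bar e) = z_i(e)$, which is an integer by Lemma \ref{integral}.

Let $e_1, \ldots, e_k$ be the edges that leave the vertex $H$. As $g$ runs over representatives of $Q/\langle \eta_i \rangle$ and $j$ runs from $1$ to $k$, the edges $g^{-1}e_j$ project bijectively to the edges of $X_U$. By Lemma \ref{edge},
$$\|c\| = \sum_{j=1}^k \sum_g |z_i(g^{-1}e_j)| = \sum_{j=1}^k \sum_{z \in Z_i} |z(e_j)| \leq kC_0. \qedhere$$
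\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem \ref{conj}]
Let $\eta = \eta_i$. We may assume that $\eta \neq 1$. Choose open normal subgroups $H_1 \supset H_2 \supset \cdots$ with trivial intersection and with $\eta \notin H_1$. Put $U_j = \langle \eta \rangle H_j$. The intersection of the $U_j$ is the closed subgroup $\{ \eta^a \mid a \in \Z_p \}$. By Proposition \ref{bounded}, the cycles $c_j = [\eta]_{U_j}$ are integral and $\|c_j\| \leq C(A)$. They are nonzero, because $\eta$ generates the nontrivial abelian quotient $U_j/H_j$.

Let $Y_j \subset X_{U_j}$ be the union of the closed edges on which $c_j$ is nonzero. It has at most $C(A)$ edges. Since $c_{j+1}$ projects to $c_j$, the image of $Y_{j+1}$ contains $Y_j$. So the numbers of edges and of vertices of $Y_j$ are nondecreasing and bounded. After discarding finitely many terms we may assume that they are constant. Then each projection restricts to an isomorphism $Y_{j+1} \to Y_j$ of labeled graphs.

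The graph $Y_1$ supports a nonzero cycle, so it contains an embedded circuit $\gamma_1$. Choose a starting vertex and a direction, and let $w \in F$ be the word that $\gamma_1$ reads. The isomorphisms give circuits $\gamma_j \subset Y_j$ that read the same word $w$. Their starting vertices form a decreasing sequence of cosets of the $U_j$, which by compactness have a common element $g$. Then $gwg^{-1} \in U_j$ for all $j$, so
$$gwg^{-1} = \eta^a$$
for some $a \in \Z_p$. By (b), $\gamma_1 = a c_1$ as cycles. On an edge $e$ of $\gamma_1$ this says that $a\, c_1(e) = \pm 1$. Hence $ab = 1$ for the integer $b = \pm c_1(e)$, and
$$\eta = \eta^{ab} = g w^b g^{-1}.$$
Finally, $c_1 = b\gamma_1$, so the length of $w^b$ is at most $|b| \cdot \|\gamma_1\| = \|c_1\| \leq C(A)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{cappell-shaneson} S. E. Cappell and J. L. Shaneson, {\em The codimension two placement problem and homology equivalent manifolds}, Ann. of Math. 99 (1974), 277--348.

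\bibitem{cha} J. C. Cha, {\em Link concordance, homology cobordism, and Hirzebruch-type defects from iterated $p$-covers}, J. Eur. Math. Soc. 12 (2010), 555--610.

\bibitem{chako} J. C. Cha and K. H. Ko, {\em Signature invariants of covering links}, Trans. Amer. Math. Soc. 358 (2006), 3399--3412.

\bibitem{cochran87} T. D. Cochran, {\em Link concordance invariants and homotopy theory}, Invent. Math. 90 (1987), 635--645.

\bibitem{cl} T. D. Cochran and J. P. Levine, {\em Homology boundary links and the Andrews--Curtis conjecture}, Topology 30 (1991), 231--239.

\bibitem{co93} T. D. Cochran and K. E. Orr, {\em Not all links are concordant to boundary links}, Ann. of Math. 138 (1993), 519--554.

\bibitem{co94} T. D. Cochran and K. E. Orr, {\em Homology boundary links and Blanchfield forms: concordance classification and new tangle-theoretic constructions}, Topology 33 (1994), 397--427.

\bibitem{cot} T. D. Cochran, K. E. Orr, and P. Teichner, {\em Knot concordance, Whitney towers and $L^2$-signatures}, Ann. of Math. 157 (2003), 433--519.

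\bibitem{cot2} T. D. Cochran, K. E. Orr, and P. Teichner, {\em Structure in the classical knot concordance group}, Comment. Math. Helv. 79 (2004), 105--123.

\bibitem{cs} M. Culler and P. B. Shalen, {\em Varieties of group representations and splittings of 3-manifolds}, Ann. of Math. 117 (1983), 109--146.

\bibitem{dhp} C. W. Davis, S. Harvey, and J. Park, {\em Concordance to boundary links and the solvable filtration}, arXiv:2305.11268.

\bibitem{fq} M. H. Freedman and F. Quinn, {\em Topology of 4-manifolds}, Princeton University Press, 1990.

\bibitem{friedl} S. Friedl, {\em Link concordance, boundary link concordance and eta-invariants}, Math. Proc. Cambridge Philos. Soc. 138 (2005), 437--460.

\bibitem{gl} P. Gilmer and C. Livingston, {\em The Casson--Gordon invariant and link concordance}, Topology 31 (1992), 475--492.

\bibitem{harvey02} S. Harvey, {\em On the cut number of a 3-manifold}, Geom. Topol. 6 (2002), 409--424.

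\bibitem{harvey08} S. Harvey, {\em Homology cobordism invariants and the Cochran--Orr--Teichner filtration of the link concordance group}, Geom. Topol. 12 (2008), 387--430.

\bibitem{heck} P. Heck, {\em Twisted homology cobordism invariants of knots in aspherical manifolds}, arXiv:1005.4435.

\bibitem{hillman} J. A. Hillman, {\em A non-homology boundary link with zero Alexander polynomial}, Bull. Austral. Math. Soc. 16 (1977), 229--236.

\bibitem{horowitz} R. D. Horowitz, {\em Characters of free groups represented in the two-dimensional special linear group}, Comm. Pure Appl. Math. 25 (1972), 635--649.

\bibitem{km} M. A. Kervaire and J. W. Milnor, {\em Groups of homotopy spheres: I}, Ann. of Math. 77 (1963), 504--537.

\bibitem{ks} R. C. Kirby and L. C. Siebenmann, {\em Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Studies 88, Princeton University Press, 1977.

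\bibitem{ks2} R. C. Kirby and L. C. Siebenmann, {\em Normal bundles for codimension 2 locally flat imbeddings}, Lecture Notes in Math. 438, Springer, 1975, 310--324.

\bibitem{levine89} J. P. Levine, {\em Link concordance and algebraic closure, II}, Invent. Math. 96 (1989), 571--592.

\bibitem{levine94} J. P. Levine, {\em Link invariants via the eta invariant}, Comment. Math. Helv. 69 (1994), 82--119.

\bibitem{livingston} C. Livingston, {\em Links not concordant to boundary links}, Proc. Amer. Math. Soc. 110 (1990), 1129--1131.

\bibitem{rz} L. Ribes and P. Zalesskii, {\em Profinite groups}, second edition, Springer, 2010.

\bibitem{serre} J.-P. Serre, {\em Trees}, Springer, 1980.

\bibitem{smythe} N. Smythe, {\em Boundary links}, Topology Seminar, Wisconsin, 1965, Princeton University Press, 1966, 69--72.

\bibitem{stallings} J. Stallings, {\em Homology and central series of groups}, J. Algebra 2 (1965), 170--181.

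\bibitem{wall} C. T. C. Wall, {\em Surgery on compact manifolds}, Academic Press, 1970.

\end{thebibliography}

\end{document}
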